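# NON–ABELIAN MONOPOLES AND EVEN 4–MANIFOLDS WITH $b^+=1$

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that $H$ and $H\oplus E_8$ are the only even intersection forms of closed smooth 4–manifolds with $b^+=1$, with no assumption on the fundamental group. The proof rests on a quadratic relation between Seiberg–Witten invariants, obtained from a $U(2)$ monopole equation with two spinors.

S. Donaldson showed in [6] that a definite intersection form of a smooth 4–manifold is diagonal, whatever the fundamental group. His first result on indefinite forms, Theorem B of [5], says that an even form with $b^+=1$ is the hyperbolic plane $H$, provided that the first homology has no 2–torsion. The proviso is necessary, since the Enriques surface has the form $H\oplus E_8$. Here $E_8$ is taken to be negative definite. The purpose of this paper is to show that no further form occurs.

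**Theorem 1.** *Let $X$ be a closed oriented smooth 4–manifold with even intersection form and $b^+(X)=1$. Then the intersection form of $X$ is $H$ or $H\oplus E_8$.*

*Consequently, the intersection forms of closed smooth 4–manifolds with $b^+=1$ are exactly $H$, $H\oplus E_8$ and $\langle1\rangle\oplus n\langle-1\rangle$, $n\ge0$.*

The geography of even 4–manifolds has two sides. Examples with prescribed fundamental group were constructed by C. Bohr in [3]. On the side of obstructions, the central problem is the 5/4–conjecture [2, 14]. It asserts that a smooth 4–manifold with form $pE_8\oplus qH$ satisfies $|p|\le q$, and connected sums of Enriques surfaces show that this would be sharp. Theorem 1 is the case $q=1$. We do not settle the cases $q\geq 2$.

M. Furuta proved the inequality for spin manifolds [9]. Bohr [2] and R. Lee and T.–J. Li [14] applied his theorem to spin coverings. This gives the conjecture for several classes of fundamental groups, including the finite and the abelian ones, and whenever the 2–primary torsion of $H_1(X;\mathbb Z)$ is cyclic or $\mathbb Z_2\oplus\mathbb Z_2$. In general the first Betti number of the covering is not under control. For $q=1$, the general estimate of [2] bounds $p$ only by the number of cyclic summands of the 2–primary torsion. For symplectic manifolds, Theorem 1 follows from work of A.–K. Liu [15], see [11].

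J.–H. Kim has proposed a proof of the whole conjecture [13]. M. Hamilton [11] reports that doubts have been raised about it and treats the conjecture as open. (The preprint version restricts the monopole map to eigenspaces of a symmetry of order four, and we see no reason why the quadratic terms should preserve them.) We make no use of that argument. Theorem 1 also makes Hamilton's estimate for conformal systoles [11] unconditional for all 4–manifolds with $b^+=1$.

We deduce Theorem 1 in section 4 from a statement which does not involve the parity of the form. Suppose that $b_1(X)=0$ and $b^+(X)=1$, and fix a metric and a self–dual harmonic form $\omega\ne0$. Call a class $x\in H^2(X;\mathbb R)$ *forward* if $x^2\ge0$ and $x\cdot\omega\ge0$. For a $\mathrm{Spin}^c$–structure $\mathfrak s$ with real Chern class $c(\mathfrak s)$, put
$$d(\mathfrak s)=\tfrac14\left(c(\mathfrak s)^2-2\chi(X)-3\sigma(X)\right).$$
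Let $SW(\mathfrak s)$ be the Seiberg–Witten invariant in the chamber given by a large multiple of $\omega$, with the conventions of section 1. We call $\mathfrak s$ *basic* if $SW(\mathfrak s)\neq0$.

**Theorem 2.** *Suppose that $b_1(X)=0$ and $b^+(X)=1$. For every basic $\mathfrak s$ there is a basic $\mathfrak s_0$ such that $d(\mathfrak s_0)=0$ and $c(\mathfrak s)-c(\mathfrak s_0)$ is forward.*

This in turn follows from a quadratic relation, proved in section 3. Let $\mathrm{Tor}$ denote the torsion subgroup of $H^2(X;\mathbb Z)$.

**Theorem 3.** *Suppose that $b_1(X)=0$, $b^+(X)=1$ and $d(\mathfrak s)>0$, and let $t\in\mathrm{Tor}$. Assume that $SW(\mathfrak s+a)\,SW(\mathfrak s+t-a)=0$ for every $a\in H^2(X;\mathbb Z)\setminus\mathrm{Tor}$ with $a^2\ge0$. Then*
$$\sum_{a\in\mathrm{Tor}}SW(\mathfrak s+a)\,SW(\mathfrak s+t-a)=0 .$$

The proof uses a circle action on a moduli space of $U(2)$ monopoles with two spinors, whose fixed points are pairs of Seiberg–Witten monopoles. Localization on spaces of non–abelian monopoles goes back to Pidstrigach–Tyurin [18] and Okonek–Teleman [17], and was developed by Feehan–Leness [8]. Large perturbations were introduced by Taubes [19]. The pointwise algebra in Lemma 2 is familiar from $U(N)$ vortices with $N$ flavours [12], and the action rotating the spinors is used for abelian equations in [4]. In our setting, the large perturbation separates a bounded part of the moduli space from the rest. The strata created by bubbling can then be handled homologically, without a gluing theorem.

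All 4–manifolds below are smooth, connected and oriented, and closed unless a boundary is mentioned. In sections 1 to 3 we assume that $b_1(X)=0$ and $b^+(X)=1$. Unmarked norms $\|\cdot\|$ are $L^2$–norms.

## 1. A monopole equation with two spinors

Fix $\mathfrak s$, with spinor bundles $S^\pm$ and a $\mathrm{Spin}^c$–connection. Write $d=d(\mathfrak s)=2k-2$, where $k$ is the complex index of the Dirac operator. For a Hermitian bundle $E$ with unitary connection $A$, the Weitzenböck formula on $S^+\otimes E$ reads
$$D_A^*D_A=\nabla_A^*\nabla_A+R+\rho(F_A^+),$$
where $\rho$ is Clifford multiplication and $R$ is a fixed endomorphism of $S^+$. For a tuple $\Psi$ of sections of $S^+\otimes E$, define $\mu(\Psi)\in\Omega^+(\mathfrak u(E))$ by $\langle\mu(\Psi),f\rangle=\langle\rho(f)\Psi,\Psi\rangle$. We consider the equations
$$D_A\Psi=0,\qquad F_A^+=\mu(\Psi)-\eta\cdot 1_E,\qquad \eta=ir\omega+\eta_0, \tag{1}$$
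where $r\ge1$ and $\eta_0\in i\Omega^+$ satisfies $|\eta_0|\le1$.

Pair the second equation with $F_A^+$ and use the Weitzenböck formula. As $\omega$ is closed and self–dual, we obtain
$$\tfrac12\|F_A^+\|^2+\|\nabla_A\Psi\|^2\le C(1+\|\Psi\|^2)+2\pi r\,c_1(E)\cdot\omega . \tag{2}$$
The constants in this section do not depend on $r$, on $\eta_0$, or on the bundle $E$, which will have rank one or two.

If $E$ is a line bundle with $c_1(E)=a$ and $\Psi$ is a single spinor, then (1) is the Seiberg–Witten equation for $\mathfrak s+a$. Let $M(a)$ be its moduli space. We use the following standard facts [16].

* The solutions satisfy $|\Psi|^2\le Cr$.
* If $\eta_0$ is generic and $r$ is large compared with $a\cdot\omega$, then $M(a)$ is regular and contains no point with $\Psi=0$. It is a closed oriented manifold of even dimension $d(\mathfrak s+a)$ in the space $\mathcal B^*(a)\simeq\mathbb CP^\infty$ of gauge classes with $\Psi\neq0$.
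* In this situation $SW(\mathfrak s+a)$ is the integral over $M(a)$ of a power of the Chern class $U$ of the base point fibration. In particular it vanishes exactly when $M(a)$ is null–homologous in $\mathcal B^*(a)$.

**Lemma 1.** *There is a constant $C_0$ such that $M(a)$ is empty if $a\cdot\omega<-C_0$. In particular $c(\mathfrak s')\cdot\omega$ is bounded below for basic $\mathfrak s'$.*

*Proof.* Insert $|\Psi|^2\le Cr$ into (2) and divide by $r$. □

Now fix $t\in\mathrm{Tor}$ and a line bundle $\Lambda$ with $c_1(\Lambda)=t$. For $\ell\ge0$, let $E_\ell$ be the $U(2)$–bundle with determinant $\Lambda$ and $c_2(E_\ell)=-\ell$. A *configuration of level $\ell$* consists of a connection $A$ on $E_\ell$ and a pair $\Psi=(\psi_1,\psi_2)$ of sections of $S^+\otimes E_\ell$.

There is a splitting $E_\ell=L_1\oplus L_2$ with $c_1(L_1)=a$ if and only if $a^2=\ell$. Taking direct sums, with $\psi_1$ in $S^+\otimes L_1$ and $\psi_2$ in $S^+\otimes L_2$, we obtain a set of solutions of (1),
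$$F_a=M(a)\times M(t-a),\qquad a^2\geq0 .$$
If $F_a$ is not empty, then $|a\cdot\omega|\le C_0$ by Lemma 1. Since $b^+=1$, only finitely many classes with $a^2\ge0$ satisfy this bound. For large $r$, both factors of $F_a$ compute the Seiberg–Witten invariants for all these classes.

**Definition 1.** A configuration is *full* if the section $\psi_1\wedge\psi_2$ of $S^+\otimes S^+\otimes\Lambda$ is not identically zero.

For two spinors the map $\mu$ is not proper, so the usual a priori bound is lost. The next lemma replaces it.

**Lemma 2.** *Let $K$ be sufficiently large. Then for all sufficiently large $r$, every solution of (1), of any level, with $\|\Psi\|^2\le Kr$ is full and satisfies $\|\Psi\|^2<Kr$.*

*Proof.* We first solve the algebraic equation $\mu(\Phi)=i\omega\cdot1_E$ at a point where $\omega\neq0$. In an eigenbasis of $S^+$ for $\rho(i\omega)$, the pair of spinors $\Phi$ becomes a pair of linear maps $\alpha,\beta\colon\mathbb C^2\to E$. The equation becomes
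$$\alpha\alpha^*-\beta\beta^*=\gamma|\omega|\cdot 1_E,\qquad\alpha\beta^*=0,$$
with a universal constant $\gamma>0$. By the first identity $\alpha$ is invertible, and so $\beta=0$ by the second. Hence $|\Phi|^2=2\gamma|\omega|$, and the wedge product of the two spinors is not zero.

Let $K>2\gamma\int_X|\omega|$. Consider solutions with $r_n\to\infty$ and $\|\Psi_n\|^2\le Kr_n$, and put $\Phi_n=\Psi_n/\sqrt{r_n}$. The last term in (2) vanishes, because $t$ is torsion. Thus $\|\nabla\Phi_n\|$ is bounded and $\|F^+_{A_n}\|=O(\sqrt{r_n})$. By (1),
$$\|\mu(\Phi_n)-i\omega\cdot 1_E\|\longrightarrow0 .$$
Kato's inequality bounds the functions $|\Phi_n|$ in $W^{1,2}$. After passing to a subsequence, they converge in $L^2$ and almost everywhere, and $|\mu(\Phi_n)-i\omega\cdot 1_E|\to0$ almost everywhere. Moreover $\omega\ne0$ almost everywhere, by unique continuation.

At almost every $x$, the sequence $\Phi_n(x)$, written in unitary frames, is therefore bounded, and all its limit points solve the algebraic equation. It follows that $\Psi_n$ is full for large $n$, and that $\|\Phi_n\|^2\to2\gamma\int|\omega|<K$. So there is no sequence of counterexamples with $r_n\to\infty$. □

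We fix $K$ so large that, in addition, $\|\Psi\|^2\le Kr$ on every $F_a$. We then fix a large $r$ and a generic $\eta_0$. From now on constants may depend on these choices.

## 2. Perturbations and compactness

Let the circle $T$ act on configurations by $(\psi_1,\psi_2)\mapsto(\psi_1,\lambda\psi_2)$. We need a large supply of $T$–equivariant perturbations which are insensitive to bubbling.

Choose sections $\xi_1,\xi_2,\dots$ of $(S^+)^*$ whose span is dense in $C^0$, scaled so that $\sum_n\|\xi_n\|_{C^m}<\infty$ for every $m$. Given a configuration, enumerate the sections
$$(1+\nabla_A^*\nabla_A)^{-1}(\xi_n\psi_1),\qquad(1+\nabla_A^*\nabla_A)^{-1}(\xi_n\psi_2)$$
of $E_\ell$ as $e_1,e_2,\dots$, in a fixed order. Each $e_i$ has $T$–weight $w_i\in\{0,1\}$.

Let $\Pi$ be the Fréchet space of families $p=(\theta_i,\kappa_{ij})$ whose $C^m$–norms are summable for every $m$, where $\theta_i\in\Gamma(S^-\oplus S^-)$ and $\kappa_{ij}=-\bar\kappa_{ji}\in\Omega^+\otimes\mathbb C$. The perturbed equations are
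$$D_A\Psi=\sum_i\theta_i\otimes e_i,\qquad F_A^+=\mu(\Psi)-\eta\cdot 1_E+\sum_{i,j}\kappa_{ij}\otimes e_ie_j^* . \tag{3}$$
They are gauge invariant. They are also $T$–equivariant, if the two components of $\theta_i$ are given the weights $-w_i$ and $1-w_i$, and $\kappa_{ij}$ the weight $w_j-w_i$. As a real representation, $\Pi$ is thus the sum of a trivial part $\Pi^0$ and a complex space $\Pi^1$ of weight one.

**Lemma 3.** *For a smooth full configuration, finitely many of the $e_i$ span every fibre of $E_\ell$. The two sums in (3) can be given any prescribed values $\phi$ and $f$ by a suitable choice of $p$.*

*Proof.* Suppose that a non–zero vector in the fibre over $x$ is orthogonal to all $e_i(x)$. The corresponding Green's function $g$ of $1+\nabla_A^*\nabla_A$, with pole at $x$, is integrable and orthogonal to all $\xi\psi_1$ and $\xi\psi_2$. So $g$ vanishes on the open set where $\psi_1\wedge\psi_2\ne0$. By Aronszajn's unique continuation theorem it vanishes on $X\setminus\{x\}$, which is absurd. As $X$ is compact, the $e_i$ with $i$ in some finite set $J$ span everywhere.

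Put $e^i=(\sum_{j\in J}e_je_j^*)^{-1}e_i$. The required perturbation is
$$\theta_i=\langle\phi,e^i\rangle,\qquad\kappa_{ij}=\langle fe^j,e^i\rangle\qquad(i,j\in J), \tag{4}$$
with all other components zero. □

From now on we keep the connection $\det A$ in Coulomb gauge relative to a fixed flat connection on $\Lambda$. Since $b_1(X)=0$, the remaining gauge transformations are products of constant scalars and transformations of determinant one.

**Lemma 4.** *Let $(A_n,\Psi_n)$ solve (3) with perturbations $p_n\to p$, and let $\|\Psi_n\|$ be bounded. After passing to a subsequence, the level $\ell$ is constant and the following hold.*

*(a) The sections $\Psi_n$ and $e_{i,n}$ are bounded in $L^\infty$, and their covariant derivatives are bounded in $L^2$.*

*(b) There are a finite set $Z\subset X$ and a smooth solution $(A,\Psi)$ of level $\ell'\ge\ell$ for $p$ with the following property. After bundle isomorphisms of determinant one over $X\setminus Z$, the $A_n$, $\Psi_n$ and $e_{i,n}$ converge to $A$, $\Psi$ and $e_i$ in $C^\infty_{loc}(X\setminus Z)$.*

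*(c) If $\ell'=\ell$, then $Z$ can be taken to be empty.*

*Proof.* We omit the index $n$ in the estimates, and write $|e|^2=\sum|e_i|^2$. Let $\Delta$ be the non–negative Laplacian on functions. By Kato's inequality, $|e|\le C(1+\Delta)^{-1}|\Psi|$. Since $W^{2,2}\subset L^q$, the function $|e|$ is bounded in $L^q$ for every $q<\infty$.

The Weitzenböck formula and the definition of the $e_i$ give
$$\tfrac12\Delta|\Psi|^2+|\nabla\Psi|^2+|\mu(\Psi)|^2\le C(1+|e|^2)|\Psi|^2+C(|e|+|\nabla e|)|\Psi|,$$
$$\tfrac12\Delta|e|^2+|\nabla e|^2\le C|e||\Psi| .$$
Add these and absorb the term containing $|\nabla e|$. The function $v=|\Psi|^2+|e|^2$ then satisfies
$$\Delta v+|\nabla\Psi|^2+|\nabla e|^2\le C(1+|e|^2)\,v .$$
The coefficient on the right is bounded in $L^q$ for some $q>2$. Moser iteration [10, Chapter 8] gives $\sup v\le C\|v\|_{L^1}$. Integrating the inequality now proves (a).

By (3), $F^+_{A_n}$ is bounded in $L^\infty$. The Chern–Weil identity
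$$\|F_{A_n}^+\|^2-\|F_{A_n}^-\|^2=8\pi^2\ell \tag{5}$$
bounds both $\ell$ and $\|F_{A_n}\|$. The determinant connections are bounded in every $W^{1,q}$.

We apply Uhlenbeck's compactness argument [7, §4.4] to the trace–free parts. Along a subsequence, the curvature concentrates only at a finite set $Z$. On small balls away from $Z$ there are Coulomb gauges in which $A_n$ is small in $L^4$. In these gauges, (3) and the equations defining the $e_i$ form an elliptic system for $(A,\Psi,e)$. The bound on $F^+$ gives $W^{1,q}$–bounds on $A_n$, and bootstrapping from (a) bounds all derivatives. The estimates for the $e_i$ are summable in $i$, by the choice of the $\xi_n$. Patching the gauges yields a limit over $X\setminus Z$.

The limit has $F\in L^2$ and $F^+\in L^\infty$. A connection with $L^2$ curvature on a punctured 4–ball is gauge equivalent, near the puncture, to a $W^{1,2}$–connection on the ball [20, Theorem 2.1]. In a Coulomb gauge on a small ball, the bound on $F^+$ improves this to $W^{1,q}$ for all $q$. The limits of $\Psi_n$ and $e_{i,n}$ are bounded with derivatives in $L^2$, so they satisfy their equations weakly across $Z$. By elliptic regularity everything extends smoothly, on a bundle with determinant $\Lambda$ and some second Chern number $-\ell'$. As $1+\nabla_A^*\nabla_A$ is invertible, the limit of $e_{i,n}$ is the section $e_i$ belonging to $(A,\Psi)$. So $(A,\Psi)$ solves (3).

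Finally, $\|F^+_{A_n}\|\to\|F_A^+\|$ by dominated convergence, while $\|F_A^-\|\le\liminf\|F^-_{A_n}\|$. Hence (5) gives $\ell'\ge\ell$. If equality holds, no curvature concentrates and $Z$ is empty. □

We now put all levels into one space, forgetting the positions of the bubbles. Let $\hat{\mathcal B}_\ell$ be the set of full configurations of level $\ell$, modulo gauge transformations of determinant one. Let $\mathcal B_\ell$ be its quotient by the constant scalars. Write $\hat{\mathcal B}$ and $\mathcal B$ for the unions over $\ell\ge0$.

**Definition 2.** The *observables* of a configuration are
$$|\Psi|^2,\quad\langle e_i,e_j\rangle,\quad\langle\nabla_Ae_i,e_j\rangle,\quad\langle\Psi,e_i\rangle,\quad\psi_1\wedge\psi_2,\quad e_i\wedge e_j .$$
They are sections of bundles which do not depend on $\ell$. We give $\hat{\mathcal B}$ the topology of $L^1$–convergence of each observable, and $\mathcal B$ the quotient topology.

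Suppose that two full configurations have the same observables of the first four kinds. By Lemma 3, $e_i\mapsto e_i'$ defines a unitary bundle isomorphism, and it preserves connections and spinors. It has determinant one if the $e_i\wedge e_j$ agree as well. So the observables separate points, and both spaces are metrizable.

A scalar $\lambda$ multiplies $\psi_1\wedge\psi_2$ by $\lambda^2$. Hence $\hat{\mathcal B}\to\mathcal B$ is a principal bundle for the circle $U(1)/\pm1$. Note also that in Lemma 4 all observables converge in $L^1$, since they are bounded in $L^2$ and converge locally uniformly off $Z$.

**Lemma 5.** *The fixed points of $T$ in $\mathcal B$ are the configurations which split as $E_\ell=L_1\oplus L_2$, with $\psi_1$ in $S^+\otimes L_1$ and $\psi_2$ in $S^+\otimes L_2$. Elsewhere the action is free. The action lifts to $\hat{\mathcal B}$ so as to be trivial over the fixed points.*

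*Proof.* Suppose that $\lambda\neq1$ fixes the class of $(A,\Psi)$. Then there is a parallel gauge transformation $g$ with $g\psi_1=\psi_1$ and $g\psi_2=\lambda\psi_2$. Both spinors are non–zero, so $g$ has the eigenvalues $1$ and $\lambda$. Its eigenbundles give the splitting. The converse is clear.

The lift is $(\psi_1,\psi_2)\mapsto(\lambda^{-1/2}\psi_1,\lambda^{1/2}\psi_2)$. It is well defined because $-1$ has determinant one. On a split configuration it is induced by a gauge transformation of determinant one. □

Similarly, a gauge transformation which fixes a full configuration is the identity. The Sobolev completion of each $\mathcal B_\ell$ is therefore a Banach manifold. On it, (3) is a Fredholm equation whose linearization differs from that of (1) by a compact operator. Each spinor contributes the complex index $2k+\ell$, and the connection contributes the real index $-8\ell-4(1+b^+)$. The total real index is
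$$4(2k+\ell)-8\ell-8=4d-4\ell . \tag{6}$$

## 3. The quadratic relation

We now assume the hypotheses of Theorem 3. The sets $F_a$ with $a\notin\mathrm{Tor}$ need not be empty, and solutions of level zero may bubble towards them. We enlarge the moduli space until these sets become null–homologous.

**Proposition 1.** *There are a finite dimensional representation $P=P^0\oplus P^1$ of $T$, with $P^0$ trivial and $P^1$ of weight one, and a locally compact invariant subspace $N\subset\mathcal B\times P$, with the following properties.*

*(a) The part $N_\ell$ of level $\ell$ is a smooth manifold of dimension $4d-4\ell+\dim P$, cut out transversely by equations of the form (3). For every $\ell$, the union of the $N_{\ell'}$ with $\ell'\ge\ell$ is closed in $N$.*

*(b) The set $Q=\{(x,0)\in N:\|\Psi\|^2\le Kr\}$ is compact, and open in $N\cap(\mathcal B\times0)$. Its fixed point set is the union of the $F_a$.*

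*(c) The fixed point set of $N$ is the topological disjoint union of oriented manifolds $Y_a\supset F_a$, indexed by $a=c_1(L_1)$. The projection $Y_a\to P^0$ is transverse to $0$ along $F_a$.*

*(d) If $a\notin\mathrm{Tor}$, then $F_a$ is null–homologous in $Y_a$.*

*Proof.* We shall construct equivariant maps $\pi\colon P\to\Pi$ and $h\colon\mathcal B\times P\to\Pi$, where $\pi(0)=0$ and $h$ vanishes at the fixed points together with its first derivative. The space $N$ will be an open subset of
$$N'=\{(x,y)\in\mathcal B\times P:\ x\text{ solves (3) with }p=\pi(y)+h(x,y)\}.$$

*Step 1: the null–homologies.* Consider one of the finitely many $a\notin\mathrm{Tor}$ with $F_a\ne\emptyset$. By hypothesis one factor of $F_a$, say $M(a)$, is null–homologous in its configuration space.

There is a manifold $W$ which contains $M(a)$ as a null–homologous submanifold, together with a smooth family of smooth configurations $W\to\mathcal B^*(a)$ extending the inclusion. Indeed, the inclusion is homotopic to a map into a projective subspace $\mathbb CP^m\subset\mathcal B^*(a)$. Lift this map to an embedding in $W=\mathbb CP^m\times\mathbb R^{m'}$ and apply homotopy extension.

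Taking direct sums gives a family $x(w)$ of split configurations, for $w\in V=W\times M(t-a)$. They are full, because $\psi_1$ is not zero and the harmonic spinor $\psi_2$ is non–zero on a dense set. Choose a compact set $V_0\subset V$ which contains $F_a$ and in which $F_a$ bounds. Near $V_0$ a single finite set $J$ serves in Lemma 3.

Apply (4) to the error with which $x(w)$ fails to solve (1). This gives a perturbation $p(w)$, smooth in $w$, for which $x(w)$ solves (3). It vanishes for $w\in F_a$. It lies in $\Pi^0$, because (4) is gauge invariant and $T$–equivariant. Embed $V$ properly in some $\mathbb R^q$, and extend $p$ from a neighbourhood of $V_0$ to a smooth map $\mathbb R^q\to\Pi^0$. Put
$$P_a=\mathbb R\times\mathbb R^q,\qquad\pi_a(\varepsilon,w)=\varepsilon\,p(w).$$

Then $w\mapsto(x(w),1,w)$ maps $V_0$ to fixed solutions. Its restriction to $F_a$ is homotopic, through fixed solutions, to $w\mapsto(x(w),0,0)$: first shrink the coordinate $\varepsilon$ to zero, and then the last coordinate. The image of $V_0$ and the track of this homotopy form a compact set $\Gamma_a$ of fixed solutions in which $F_a$ bounds.

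*Step 2: regularity at the fixed points.* Let $P$ be the sum of the trivial representations $P_a$ and a finite dimensional invariant subspace $P'\subset\Pi$. Let $\pi$ be the sum of the $\pi_a$ and the inclusion of $P'$. The union $\Gamma$ of all the $\Gamma_a$ and all the $F_a$ is compact in the $C^\infty$–topology. By Lemma 3, we can choose $P'$ such that the linearized equations, including the variable $y$, are surjective along $\Gamma$. Neither the fixed solutions nor the linearizations at them will be affected by $h$.

*Step 3: regularity elsewhere.* The observables of the first four kinds separate the points of $\mathcal B$, and their components have weight $0$ or $\pm1$. Integrate those of weight $\pm1$ against a countable dense set of test sections, conjugate where necessary, and add the coordinates of $P^1$. We obtain countably many functions $f\colon\mathcal B\times P\to\mathbb C$ of weight one whose common zero set is the fixed point set. They are continuous, and smooth on each level.

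Put $g=f/\sqrt{1+|f|^2}$. Enumerate as $h_1,h_2,\dots$ the equivariant maps
$$|g|^2p^0,\qquad|g|^2g\,p^1,$$
where $p^0$ and $p^1$ run through countable dense subsets of $\Pi^0$ and $\Pi^1$. Consider the Banach space of series $h=\sum\varepsilon_nh_n$ with real coefficients and $\sum C_n|\varepsilon_n|<\infty$. We let the $C_n$ grow so fast that these series converge uniformly in $\Pi$, and converge with all derivatives on bounded sets of Sobolev configurations of each level. Every such $h$ is continuous and has relatively compact image in $\Pi$.

At a solution which is not fixed, some $g$ is non–zero. By Lemma 3, the variations of $h$ then span a dense subspace of the target of the linearized equations. The Sard–Smale theorem shows that, for generic $h$, all points of $N'$ which are not fixed are regular.

We choose $h$ generic and small. If $h$ is small enough, then on $\{(x,0)\in N':\|\Psi\|^2\le Kr\}$ we have $\|\Psi\|^2<Kr$, and $\|\psi_1\wedge\psi_2\|_{L^1}$ is bounded away from zero. Otherwise we could let $h\to0$, and Lemma 4 would produce a solution of (1) contradicting Lemma 2.

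*Step 4: the topology.* By Lemma 4, a closed subset of $N'$ is compact if $\|\Psi\|$ and $|y|$ are bounded on it and $\|\psi_1\wedge\psi_2\|_{L^1}$ is bounded away from zero. So $N'$ is locally compact, and the set considered at the end of Step 3 is compact. The same lemma shows that the level cannot decrease in a limit, and that on each level the topology of $N'$ is the $C^\infty$–topology.

Fixed solutions do not bubble. Along a convergent sequence of them, $\|F_A\|$ is bounded, so only finitely many classes $a$ occur. The bound on $F_A^+$ then bounds the two abelian connections in $W^{1,q}$, in Coulomb gauge, and a subsequence converges smoothly. Hence the fixed point set of $N'$ is the topological disjoint union of its parts indexed by $a$, each with the $C^\infty$–topology. In particular the fixed points which are not regular form a closed set, disjoint from $\Gamma$.

Let $N$ be the complement of this set. Then (a) follows from (6), (b) from Step 3, and (d) from Step 1. The manifolds $Y_a$ are oriented by $P^0$ and the determinant lines of the two Seiberg–Witten problems. The transversality in (c) is the regularity of $M(a)$ and $M(t-a)$. □

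We use rational sheaf cohomology. Write $H^*_T(\mathrm{pt})=\mathbb Q[z]$, and let $H^*_{T,c}$ denote equivariant cohomology with compact supports.

**Lemma 6.** *Let $\alpha\in H^*_{T,c}(N)$ have degree less than $\dim N_0$, and suppose that it restricts to zero on $Y_a$ for every $a\notin\mathrm{Tor}$. Then*
$$\sum_{a\in\mathrm{Tor}}\int_{Y_a}\frac{\alpha}{e_T(\nu_a)}=0,$$
*where $\nu_a$ is the normal bundle of $Y_a$ in $N_0$, and $N_0$ carries any orientation.*

*Proof.* Let $n=\dim N_0$ and $\Sigma=N\setminus N_0$. The closed set $\Sigma$ has a finite filtration by closed subsets whose differences are manifolds of dimension at most $n-4$. Hence $H_c^j(N)=0$ for $j>n$, and $H^n_c(N)=H^n_c(N_0)$. The edge homomorphism of the spectral sequence of the Borel construction therefore extends integration over $N_0$ to a $\mathbb Q[z]$–linear map
$$\int\colon H^*_{T,c}(N)\longrightarrow\mathbb Q[z]$$
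of degree $-n$. For reasons of degree, $\int\alpha=0$.

The class $\alpha$ vanishes on the fixed point set $\Sigma^T$. So $\alpha|_\Sigma$ comes from $H^*_{T,c}(\Sigma\setminus\Sigma^T)$. This group is zero in high degrees, because the action on $\Sigma\setminus\Sigma^T$ is free. Thus $z^m\alpha|_\Sigma=0$ for large $m$, and $z^m\alpha$ is the image of a class $\beta\in H^*_{T,c}(N_0)$. We have $\int\beta=z^m\int\alpha=0$. Apply the localization formula of Atiyah and Bott [1] to $\beta$ on the manifold $N_0$, and divide by $z^m$. □

*Proof of Theorem 3.* We first orient $N_0$. As the Dirac operators are complex, the determinant line of the linearized equations can be oriented by orienting that of $d_A^*\oplus d_A^+$ on $\mathfrak u(E_0)$–valued forms.

We use the following result of Donaldson ([6, §3], see also [7, §7.1.6]), which holds for every fundamental group. This line is orientable over the space of connections, invariantly under gauge transformations of determinant one. Once a homology orientation is fixed, a splitting $E_0=L_1\oplus L_2$ determines an orientation, by means of the complex structure of $\mathrm{Hom}(L_2,L_1)$. The orientations determined by two splittings differ by the sign
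$$(-1)^{(c_1(L_1)-c_1(L_1'))^2}.$$
In particular all splittings with $a\in\mathrm{Tor}$ determine the same orientation, and we use this one.

Let $a\in\mathrm{Tor}$. At a point of $F_a$, the invariant part of the linearization of (1) is the sum of the two Seiberg–Witten linearizations. Up to terms of order zero, the remaining part consists of three operators:

| operator | weight | complex index |
|---|---|---|
| Dirac operator on the $L_2$–component of $\psi_1$ | $-1$ | $k$ |
| Dirac operator on the $L_1$–component of $\psi_2$ | $1$ | $k$ |
| $d_A^*\oplus d_A^+$ on $\mathrm{Hom}(L_2,L_1)$ | $1$ | $-2$ |

Let $s=\dim_{\mathbb C}P^1$. Since $2k-2=d$, it follows that along $F_a$
$$e_T(\nu_a)=\epsilon\,z^{d+s}+(\text{terms of positive degree on }F_a),$$
with a sign $\epsilon$ which does not depend on $a$.

Pull back the equivariant Thom class of $P$ to $N$. The result is supported on $N\cap(\mathcal B\times0)$. By Proposition 1(b) it has a summand supported on $Q$, which defines a class $\Theta\in H^{\dim P}_{T,c}(N)$. By (c), the restriction of $\Theta$ to $Y_a$ is $z^s$ times the Poincaré dual of $F_a$. By (d), this is zero for $a\notin\mathrm{Tor}$.

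Let $u\in H^2_T(N)$ be the equivariant Chern class of the circle bundle $\hat{\mathcal B}\to\mathcal B$, with the lift from Lemma 5. This bundle is the base point fibration for $\det E_\ell$. Over $F_a$ it is therefore the tensor product of the base point fibrations for $L_1$ and $L_2$, with trivial $T$–action. So $u$ restricts to $\pm(U_1+U_2)$, where $U_1$ and $U_2$ are the classes $U$ of the two factors.

Put $\alpha=u^d\,\Theta$. Its degree is $2d+\dim P$. This is less than $\dim N_0=4d+\dim P$, because $d>0$, and so Lemma 6 applies. For $a\in\mathrm{Tor}$, both factors of $F_a$ have the even dimension $d$. Hence $u^d$ has top degree on $F_a$, and only the leading term of the Euler class contributes. We obtain
$$0=\epsilon\,z^{-d}\sum_{a\in\mathrm{Tor}}\int_{F_a}(U_1+U_2)^d=\epsilon\,z^{-d}\binom d{d/2}\sum_{a\in\mathrm{Tor}}SW(\mathfrak s+a)\,SW(\mathfrak s+t-a).$$
This proves the theorem. □

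## 4. Even 4–manifolds and embedded spheres

When $b^+=1$, the forward classes form a closed convex cone, and $x\cdot\omega>0$ for every non–zero forward class $x$. The forward classes with $x\cdot\omega$ below a given bound form a compact set.

*Proof of Theorem 2.* Consider the basic structures $\mathfrak s'$ for which $c(\mathfrak s)-c(\mathfrak s')$ is forward. There are finitely many of them by Lemma 1, and $\mathfrak s$ is one. Among them choose $\mathfrak s_0$ with $c(\mathfrak s_0)\cdot\omega$ minimal. Since $\mathfrak s_0$ is basic, $d(\mathfrak s_0)\ge0$. Suppose that $d(\mathfrak s_0)>0$.

Let $t\in\mathrm{Tor}$, and let $a\notin\mathrm{Tor}$ satisfy $a^2\ge0$. The real Chern classes of $\mathfrak s_0+a$ and $\mathfrak s_0+t-a$ are $c(\mathfrak s_0)\pm2a$. One of them is obtained from $c(\mathfrak s_0)$ by subtracting a non–zero forward class. By minimality, the corresponding structure is not basic. So Theorem 3 applies to $\mathfrak s_0$ for every $t$.

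Taken together, these relations say that the element
$$f=\sum_{a\in\mathrm{Tor}}SW(\mathfrak s_0+a)\,[a]$$
of the group ring $\mathbb Q[\mathrm{Tor}]$ satisfies $f^2=0$. This ring is a product of fields, so $f=0$. In particular $SW(\mathfrak s_0)=0$, a contradiction. □

*Proof of Theorem 1.* Surgery on circles representing a basis of $H_1(X;\mathbb Z)$ modulo torsion does not change the intersection form. We may therefore assume that $b_1(X)=0$. By the classification of unimodular forms, the intersection form is $H\oplus pE_8$ with $p\ge0$. Thus
$$2\chi(X)+3\sigma(X)=8-8p .$$

Suppose that $p\ge1$. As the form is even, every characteristic class is divisible by two modulo torsion. Hence there is a $\mathrm{Spin}^c$–structure $\mathfrak s$ with $c(\mathfrak s)=0$, and $d(\mathfrak s)=2p-2\ge0$.

By the wall crossing formula, the invariants of $\mathfrak s$ in the two chambers differ by $\pm1$. By charge conjugation, its invariant in the chamber of $-\omega$ is $\pm SW(\bar{\mathfrak s})$; see [16, Chapter 6] for both facts. So $\mathfrak s$ or $\bar{\mathfrak s}$ is basic, and both have real Chern class zero.

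Theorem 2 now provides $\mathfrak s_0$ with $d(\mathfrak s_0)=0$ such that $-c(\mathfrak s_0)$ is forward. Therefore
$$8-8p=c(\mathfrak s_0)^2\ge0,$$
and $p=1$.

The forms $H$ and $H\oplus E_8$ are realized by $S^2\times S^2$ and the Enriques surface. An odd unimodular form with $b^+=1$ is diagonal, and is realized by a blow–up of $\mathbb CP^2$. □

In [3], even manifolds are constructed from embedded spheres in *almost characteristic* classes, that is, in classes which are characteristic up to torsion. Theorem 1 restricts such spheres.

**Corollary 1.** *Let $Z$ be a 4–manifold with $b^+(Z)=m+1$. Let $S_1,\dots,S_m$ be disjoint embedded spheres with trivial normal bundles, linearly independent in rational homology. If their rational span contains the image of a characteristic class, then $\sigma(Z)$ is $0$ or $-8$.*

*Proof.* Surgery on the spheres gives a manifold $X$ with $b^+(X)=1$ and $\sigma(X)=\sigma(Z)$. A surface in $X$ can be moved off the $m$ core circles. It then lies in $Z$ and misses the spheres, so it has intersection number zero with a characteristic class. Hence its self intersection number is even, and Theorem 1 applies to $X$. □

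**Example 1.** Suppose that $b^+(Z)=2$, and that an almost characteristic class $\xi$ with $\xi\cdot\xi>0$ is represented by an embedded sphere. Blow up $\xi\cdot\xi$ points of the sphere and apply Corollary 1. We find that $\xi\cdot\xi-\sigma(Z)$ is $0$ or $8$, whatever the fundamental group of $Z$. The value $8$ is attained by a complex line in the connected sum of $\mathbb CP^2$ and the Enriques surface.

**Example 2.** Let $Y$ be an integral homology sphere which bounds a 4–manifold with even definite form of rank at least $16$. Then $Y$ is not rationally homology cobordant to the result of $1/(2n)$–surgery on any knot in $S^3$. Such a surgery bounds a manifold with form $H$, and gluing the three pieces would contradict Theorem 1 for one of the two orientations.
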